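\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}{Definition}

\newcommand{\ep}{\varepsilon}
\newcommand{\R}{\mathbf{R}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\CC}{\mathcal{C}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[Global Continuation of Saffman--Taylor Fingers]{Global Continuation and Width Selection for Saffman--Taylor Fingers with Surface Tension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study steadily advancing fingers in a Hele-Shaw channel. For every value of the McLean--Saffman surface tension parameter we construct a convex finger which fills more than half of the channel. These fingers lie in continua which approach the half-width finger of Saffman and Taylor at one end and fill the channel at the other. It follows that every relative width between $1/2$ and $1$ occurs, and that a convex finger exists exactly when the surface tension is below an explicit threshold. We write the problem in the form ``identity plus compact'' and apply degree theory. The main step is to show that an inequality for the analytic continuation of the unit normal cannot be lost along a continuum.
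\end{abstract}

\maketitle

\section{Introduction}

We consider an inviscid finger which displaces a viscous fluid in a Hele-Shaw channel and advances without change of shape. The channel is $|y|<\pi$ and the finger has unit speed. Far behind its tip, the finger occupies a fraction $\lambda\in(0,1)$ of the channel. The dimensionless surface tension is $\sigma>0$. We also use the parameter of McLean and Saffman \cite{MS}, which they call $\kappa$:
$$\ep:=\frac{\sigma}{(1-\lambda)^2}.$$

Saffman and Taylor \cite{ST} found that for $\sigma=0$ there is a finger of every width, although their experiments at small $\sigma$ produced only widths near $1/2$. McLean and Saffman included surface tension and computed a branch of fingers along which $\lambda$ rises from $1/2$ to $1$ as $\ep$ runs from $0$ to $\infty$. To our knowledge there has been no proof that fingers with this global behavior exist. We give one here. Let
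$$\sigma_*:=2\pi^2\Big(\int_0^{\pi/2}\sqrt{\sin\theta}\,d\theta\Big)^{-2}=\frac{\Gamma(1/4)^4}{4\pi}\approx 13.75 .$$

\begin{theorem}\label{main} {\bf (Main Theorem)}
There is a set $\CC$ of symmetric fingers, with real-analytic interfaces of strictly positive curvature, which has the following properties.
\begin{enumerate}[(a)]
\item For every compact interval $I\subset(0,\infty)$, it contains a compact connected set on which $\ep$ takes every value in $I$.
\item Every finger in $\CC$ satisfies $\frac12<\lambda\le\frac12+\ep^{2/3}$.
\item As $\ep\to0$ in $\CC$, the interfaces, with their tips placed at the origin, converge locally uniformly to the Saffman--Taylor finger $x=\log\cos y$.
\item As $\ep\to\infty$ in $\CC$, we have $\lambda\to1$ and $\sigma\to\sigma_*$.
\end{enumerate}
Consequently every $\lambda\in(\frac12,1)$ is the width of a convex finger with positive surface tension. A convex symmetric finger with surface tension $\sigma>0$ exists if and only if $\sigma<\sigma_*$.
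\end{theorem}

The topology in (a) is described in Section \ref{sec:ipc}. We do not prove that $\CC$ is a single curve, and we do not prove a lower bound of order $\ep^{2/3}$ for $\lambda-\frac12$. Nor do we treat the further branches computed by Romero \cite{Ro} and Vanden-Broeck \cite{VB}, which become non-convex for large $\ep$ \cite{GMM}.

The limit $\ep\to0$ was explained formally in \cite{CDHPP}, \cite{HL}, \cite{Sh}, \cite{T}; see also \cite{Ch}. These works find that the width is fixed by terms which are exponentially small in the surface tension, and that $\lambda-\frac12$ is of order $\ep^{2/3}$.

The closest rigorous results are the following. Su \cite{Su} obtained a finger for each positive value of the surface tension parameter by a homotopy argument. As far as we know, that argument does not identify the limiting width. Tanveer and Xie \cite{TX} ruled out fingers of fixed width $\lambda<\frac12$ for small surface tension. Xie and Tanveer \cite{XT} proved that, for small surface tension and $\lambda$ near $\frac12$, existence is governed by the zeros of a Stokes constant of a nonlinear ordinary differential equation. For the existence of those zeros they rely on earlier calculations. Xie \cite{Xie} has a similar theorem for kinetic undercooling. Theorem \ref{main} has no smallness assumption and needs no information about Stokes constants.

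Our strategy is taken from the work of Ambrose, Strauss and Wright \cite{ASW} on periodic interfacial waves. They describe the interface by its tangent angle, as in \cite{HLS}, and invert the derivatives contained in the curvature. The result is an equation of the form ``identity plus compact,'' to which degree theory applies. Degree theory alone cannot distinguish one branch of fingers from another, so we need a property which persists along continua. We continue the unit normal of the interface into the fluid as a holomorphic function $m$, and the property is
$$\im m>1\quad\text{on the upper wall of the channel.}$$
It implies convexity, and it gives the upper bound in (b) in a few lines. The idea of continuing the interface equation to a differential equation in the complex plane comes from the asymptotic theory \cite{CDHPP}, \cite{T}. Amick and McLeod \cite{AM} used sign conditions on such a continuation in a model of needle crystals.

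The paper is arranged as follows. Section \ref{sec:eom} states the equations. In Section \ref{sec:tf} we reduce them to one equation on the wall. In Section \ref{sec:wall} we show that the inequality above cannot become an equality. Section \ref{sec:ipc} contains the ``identity plus compact'' formulation. In Section \ref{sec:gc} we prove compactness, compute the degree, and deduce Theorem \ref{main}.

\section{The Equations of Motion}\label{sec:eom}

We identify $(x,y)$ with $z=x+iy$. By Darcy's law the velocity is $\nabla\Phi$, where $\Phi$ is a negative multiple of the pressure.

\begin{definition}
A symmetric finger consists of a smooth curve $\Gamma$ in the channel and a function $\Phi$. The curve is symmetric in $y$ and asymptotic to $y=\pm\lambda\pi$ as $x\to-\infty$. The function is even in $y$, harmonic in the fluid region outside $\Gamma$, and smooth up to the boundary. They satisfy
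\begin{equation}\label{HS}
\begin{gathered}
\partial_\nu\Phi=\nu_1\ \text{ and }\ \Phi=\sigma\kappa\ \text{ on }\Gamma,\qquad \Phi_y=0\ \text{ on }y=\pm\pi,\\
\nabla\Phi\to(\lambda,0)\ \text{ as }x\to+\infty,\qquad \nabla\Phi\to0\ \text{ as }x\to-\infty .
\end{gathered}
\end{equation}
Here $\nu$ is the unit normal pointing into the fluid, and $\kappa$ is the curvature, which is nonnegative for a convex finger.
\end{definition}

The following obstruction is elementary. It is of the same kind as Bretherton's threshold for a bubble in a vertical tube \cite{Br}.

\begin{proposition}\label{obstruction}
A convex symmetric finger satisfies $\sigma\le\sigma_*\lambda^2$.
\end{proposition}

\begin{proof}
Let $\Psi$ be the harmonic conjugate of $\Phi$ which vanishes on the axis. In the upper half of the fluid, $y-\Psi$ is bounded and harmonic. It vanishes on $\Gamma$ and on the axis, and equals $(1-\lambda)\pi$ on the wall. Hence $q:=\partial_\nu(y-\Psi)\ge0$ on $\Gamma$.

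Parameterize the upper half of $\Gamma$ by arclength $s$, increasing toward the tip, with tangent $e^{-i\theta}$. Then $\theta$ increases from $0$ to $\pi/2$ and $\kappa=\theta_s$. The Cauchy--Riemann equations give $\sigma\theta_{ss}=\cos\theta-q$. Multiplying by $\theta_s$ and integrating from $-\infty$, we get $\frac\sigma2\theta_s^2\le\sin\theta$. Therefore
$$\lambda\pi=\int\sin\theta\,ds\ge\sqrt{\sigma/2}\int_0^{\pi/2}\sqrt{\sin\theta}\,d\theta .\qedhere$$
\end{proof}

\section{Traveling fingers}\label{sec:tf}

Let $S$ be the closed strip of points $w=\phi+i\psi$ with $0\le\psi\le\pi$. It will parameterize the upper half of the fluid, and we call the line $\psi=\pi$ the \emph{wall}. An integral sign without limits denotes the primitive which vanishes at $\phi=-\infty$.

For a continuous real function $u$ which is exponentially small at $-\infty$ and of polynomial growth at $+\infty$, put
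$$\HH u(w):=\frac1\pi\int_\R\frac{u(s)}{1+e^{s-w}}\,ds .$$
This function is holomorphic for $|\psi|<\pi$ and real on the real axis, and its imaginary part on the wall is $u$. Conversely, let $F$ be continuous on $S$, holomorphic inside, real on the real axis, of polynomial growth, and exponentially small at $-\infty$. Then $F=\HH(\im F|_{\psi=\pi})$ by the Phragm\'en--Lindel\"of principle.

Given $\ep>0$ and such a function $u$ with $|u|\le\pi/4$, define
\begin{equation}\label{PKLX}
P:=e^{\HH u},\qquad K:=\frac1\ep\int(P-1),\qquad L:=\int K,\qquad X:=L+\frac\ep2K^2 .
\end{equation}
Then $X_w=KP$. On the wall we write $K=k_1+ik_2$. On the interface, $K$ will be a multiple of the curvature and $X$ will be $\sin\theta$. The two integrations in \eqref{PKLX} invert the surface tension term.

\begin{lemma}\label{est}
Let $U(\phi):=\sup_se^{-7|s-\phi|/8}|u(s)|$ and $J:=|\int u|+U$. Then
\begin{equation}\label{H}
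\Big|\HH u(w)-\frac1\pi\int_{-\infty}^\phi u\Big|\le U(\phi)\Big(C+\frac2\pi\log\frac{\pi}{\pi-\psi}\Big),
\end{equation}
and $K,L,X$ are locally H\"older continuous on $S$. Put $J_n:=J^n+\int J^n$. If $J\le M$ on $(-\infty,\phi]$, then
\begin{gather*}
\ep|K(w)-K(\phi)|\le CJ,\qquad \ep|K|\le CJ_1,\qquad \ep|L|\le C\int J_1,\\
\Big|\ep L-\iint\HH u\Big|\le C\int J_2,
\end{gather*}
where $C$ depends only on $M$.
\end{lemma}

\begin{proof}
The kernel of $\pi\HH$ differs from $1_{s<\phi}$ by at most $1/\max\{e^{|s-\phi|}-1,\,2\cos(\psi/2)\}$. This gives \eqref{H}. Since $U\le\pi/4$, we have $|P|\le C(\pi-\psi)^{-1/2}$ locally, which gives the H\"older continuity. If $J\le M$, then
$$|P-1|\le CJ(\pi-\psi)^{-3/4},\qquad |P-1-\HH u|\le CJ^2(\pi-\psi)^{-3/4}.$$
To estimate $K$, integrate along the real axis and then vertically. To estimate $L$, integrate once more horizontally.
\end{proof}

For $\im X\ge0$, define $m=a+ib$ by
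$$X=\tfrac12(m+m^{-1}),\qquad \rho:=|m|\ge1,\qquad b\ge0 .$$
Let $\D$ be the set of $X$ for which $b>1$. It has the form $\{\im X>\beta(\re X)\}$. The function $\beta$ is smooth and Lipschitz, vanishes quadratically at $0$, is positive elsewhere, and tends to $\frac12$ at $\pm\infty$. On $\overline\D$ we set
$$\Theta(X):=\arg(1-m^{-2}),\qquad\text{so that}\qquad\tan\Theta=\frac{2ab}{\rho^4+b^2-a^2}.$$
There $\frac78\le|1-m^{-2}|\le2$ and $|\tan\Theta|\le2|a|/(a^2+2)\le1/\sqrt2$. We extend $\Theta$ to the plane by making it constant on vertical lines below $\partial\D$. Then $\Theta$ is Lipschitz, has the sign of $\re X$, and satisfies
\begin{equation}\label{Theta}
|\Theta|<\frac\pi5,\qquad\Theta=\re X+O(|X|^2),\qquad|\Theta|\le\frac{C}{(|\re X|+(\im X)^+)^{2}} .
\end{equation}

The equation we shall solve is
\begin{equation}\label{eq}
u=\T(u):=\Theta\big(X(\,\cdot+i\pi)\big).
\end{equation}
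Its linear part is
$$\T_0u:=\frac1\ep\re\Big(\iint\HH u\Big)(\,\cdot+i\pi)=\frac1\ep\,\ell*u,\qquad\ell(\phi):=\frac1\pi\int_{-\infty}^\phi\log|1-e^s|\,ds .$$
Here $|\ell|\le Ce^\phi$ for $\phi\le0$, and $|\ell|\le\phi^2/2\pi+C$ for $\phi\ge0$. In the situation of Lemma \ref{est},
\begin{equation}\label{quad}
|\T(u)-\T_0u|\le C\Big(\frac1\ep\int J_2+\ep|K|^2+|X|^2\Big).
\end{equation}
For $0<\re\mu<1$ we have
$$\HH e^{\mu\phi}=\frac{e^{\mu w}}{\sin\pi\mu},\qquad\T_0e^{\mu\phi}=\frac{\cot\pi\mu}{\ep\mu^2}\,e^{\mu\phi}.$$
Let $\gamma=\gamma(\ep)\in(0,\frac12)$ be the root of $\ep\gamma^2=\cot\pi\gamma$. It decreases with $\ep$. We put $\gamma':=\frac32\gamma$.

\begin{definition}
A solution $u$ of \eqref{eq} is \emph{admissible} if $P$ is bounded, $X$ maps the wall into $\overline\D$, and $u=Ae^{\gamma\phi}+O(e^{\gamma'\phi})$ as $\phi\to-\infty$ for some $A>0$.
\end{definition}

Translates of admissible solutions are admissible. An admissible $u$ is locally H\"older continuous by Lemma \ref{est}, so $X$ is $C^1$ up to the wall. By iteration, $u,P,K,L,X$ are smooth. We define
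$$Z:=\frac{2P}{1-m^{-2}},\qquad\text{so that}\qquad m_w=KZ .$$
Equation \eqref{eq} says that $Z$ is positive on the wall.

\begin{lemma}\label{structure}
Let $u$ be admissible.
\begin{enumerate}[(i)]
\item On the real axis, $X_w>0$ and $X$ increases from $0$ to $\infty$. Also $|X|\to\infty$ uniformly in $S$ as $\phi\to+\infty$.
\item Translate so that $X(0)=1$, and put $\theta(\phi):=\arcsin X(\phi)$ for $\phi\le0$. Then
\begin{equation}\label{Z}
\log Z(w)=\frac1\pi\int_{-\infty}^0\frac{\theta(s)}{1-e^{s-w}}\,ds .
\end{equation}
On the wall, $Z$ increases from $1$ to a limit $Z_\infty$, and $e^\phi/Z$ is increasing. On the positive real axis $Z\ge Z_\infty$. As $\phi\to+\infty$ we have $Z_w=O(e^{-\phi})$ and $P\to P_\infty:=Z_\infty/2\ge1$, uniformly in $S$.
\item On the real axis, $|K_w|\le K\le L\le X$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) We have $X=\HH(\im X)$ with $\im X\ge0$ and $X\not\equiv0$. Hence $\im X>0$ inside $S$, so that $m$ is defined there, and $X_w>0$ on the real axis. On the real axis, therefore, $K>0$, $L>0$ and $K\le\sqrt{2X/\ep}$. Since $K_w$ is bounded,
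\begin{equation}\label{Xw}
|X_w(w)|\le C\big(1+\sqrt{X(\phi)}\big).
\end{equation}
Suppose that $X$ is bounded on the real axis. Then $\im X$ is integrable and uniformly continuous on the wall, so it tends to $0$ at $+\infty$. Since $X\in\overline\D$, it follows that $X\to0$ along the wall. But by \eqref{Xw}, the right translates of $X$ converge locally uniformly on $S$ to a positive constant. This contradiction, together with \eqref{Xw}, proves (i).

(ii) On the negative real axis $m=ie^{-i\theta}$ and $Z=Pe^{-i\theta}/\cos\theta$. On the rest of $\partial S$, apart from $w=0$, we have $Z>0$. Since $\arg Z$ is bounded and $Z\to1$ at $-\infty$, formula \eqref{Z} follows. On the wall its kernel is $1/(1+e^{s-\phi})$, so $0<(\log Z)_\phi\le\frac12$. The other claims follow from \eqref{Z} and (i). In particular $P_\infty\ge1$, because $K>0$ on the real axis.

(iii) On the wall $k_2=b_\phi/Z$, so
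$$\im L=\frac{b-1}Z+\int(b-1)\frac{Z_\phi}{Z^2}\ge0 .$$
Now differentiate $L=\HH(\im L)$. The kernel $h(\phi)=1/(1+e^{s-\phi})$ satisfies $|h''|\le h'\le h$.
\end{proof}

\begin{proposition}\label{finger} {\bf (Reconstruction of the finger)}
An admissible solution gives a symmetric finger with
$$\delta:=1/Z_\infty,\qquad\lambda=1-\delta,\qquad\sigma=\ep\delta^2 .$$
Its interface is analytic and has curvature $\kappa=K/\delta>0$.
\end{proposition}

\begin{proof}
Normalize as in Lemma \ref{structure} and let $z(w):=\delta\int_0^wZ$. Since $\re Z>0$ inside $S$, this map is injective. It sends the positive real axis to $y=0$. It sends the wall to $y=\pi$, because $\delta Z\to1$ at $+\infty$. The negative real axis goes to a curve with tangent $e^{-i\theta}$ and normal $m$. This curve is asymptotic to $y=\pi-\delta\pi$, because $Z\to1$ at $-\infty$. Its curvature is $\theta_\phi/(\delta|Z|)=K/\delta$.

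Since $X_w(0)>0$, near $w=0$ the function $z$ is conformal in the variable $\sqrt w$. So the curve and its mirror image join analytically at the tip.

Let $W:=z-\delta w$ and $\Phi:=\re W$. Then $\im W=y$ on the curve, which is the kinematic condition. Also $\im W$ is constant on the wall and on the axis. The derivative $dW/dz=1-1/Z$ has the limits required in \eqref{HS}. Finally, on the curve
$$\Phi_\phi=\delta(\re Z-1)=\delta(P-1)=\sigma\kappa_\phi .$$
We add a constant to $\Phi$ and reflect in the axis.
\end{proof}

\begin{proposition}\label{width} {\bf (Upper bound for the width)}
For an admissible solution, $P_\infty\le3(1+\ep)$ and $\lambda\le\frac12+\ep^{2/3}$.
\end{proposition}

\begin{proof}
On the positive real axis $m$ takes every value in $(1,\infty)$. By Lemma \ref{structure},
\begin{equation}\label{Pbound}
P_\infty(1-m^{-2})\le P=1+\ep K_w\le1+\ep X\le1+\ep m .
\end{equation}
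Taking $m=2$ gives the first bound. Also $2\lambda-1=1-1/P_\infty\le m^{-2}+\ep m$. If $\ep<1$ we take $m=\ep^{-1/3}$, and otherwise there is nothing to prove.
\end{proof}

\section{The inequality on the wall}\label{sec:wall}

Throughout this section $u$ is admissible. Our aim is the following result.

\begin{theorem}\label{strict} {\bf (Strict inequalities)}
We have $b>1$ at every point of the wall, and $P_\infty>1$.
\end{theorem}

At a point where $b=1$, we will estimate $\int k_1k_2\,d\phi$ in two incompatible ways. One estimate uses the differential equation satisfied by $m$ on the wall. The other uses the fact that $K$ is holomorphic.

On the wall let $d\xi=\ep^{-1/2}Z\,d\phi$, and let primes denote derivatives in $\xi$. Put $Q:=1-2/Z$. This function increases from $-1$ and stays below $1$. From \eqref{PKLX},
\begin{equation}\label{ode}
m'=\sqrt\ep\,K,\qquad 2L'=(1-Q)m',\qquad 2m''=Q-m^{-2}.
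\end{equation}
In particular $b''=ab/\rho^4$. Let $E=E_1+iE_2:=2m/Z-2L$. Then
\begin{equation}\label{energy}
m'^2=Qm+m^{-1}+E,\qquad E'=-Q'm,\qquad E(-\infty)=2i .
\end{equation}
The function $E$ is holomorphic inside $S$ and real on the positive axis, and $E_w=2m(1/Z)_w\to0$ as $\phi\to+\infty$. So $E_2$ decreases to $0$ along the wall. Since also $(E_2+Q)'=-Q'(b-1)\le0$, we obtain
\begin{equation}\label{E2}
0\le E_2\le1-Q .
\end{equation}
We have $2\re L=a(1+\rho^{-2})-a'^2+b'^2$. An integration by parts therefore gives
\begin{equation}\label{flux}
-2\sqrt\ep\int k_1k_2\,d\phi=-\int(1-Q)a'b'\,d\xi=D-2b'\re L+\tfrac13b'^3,
\end{equation}
where
$$D:=\int\big[a(1+\rho^{-2})-a'^2\big]\frac{ab}{\rho^4}\,d\xi .$$

The integrand of $D$ is nonnegative where $a\le0$. Where $a>0$ we need a bound for $a'$. Fix $\xi_0\in\R$. Call a point $\xi\le\xi_0$ \emph{terminal} if $Q(\xi)>0$, $a(\xi)>0$, and $a'>0$ on $[\xi,\xi_0]$. The terminal points form an interval $(\xi_1,\xi_0]$, which may be empty.

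\begin{lemma}\label{speed}
Suppose that $\xi\le\xi_0$ is not terminal and that $a(\xi)>0$. Then at $\xi$, either
\begin{equation}\label{speed1}
a'^2-b'^2\le\tfrac12+a\min(Q,0)+a/\rho^2,
\end{equation}
or else $Q>0$ and $a'^2\le\frac12$.
\end{lemma}

\begin{proof}
Let $G:=a'^2-b'^2-a/\rho^2$. By \eqref{energy}, $G=E_1+Qa$ and $G'=Qa'$.

Suppose first that $Q(\xi)\le0$. We must show that $E_1(\xi)\le\frac12$. Let $\xi_2$ be the left endpoint of the component of $\{a>0\}$ which contains $\xi$. On this component $E_1$ is nonincreasing. If $\xi_2=-\infty$, then $E_1(\xi)\le0$. Otherwise let $\xi_3\le\xi_2$ be the last zero of $a'$. It exists because $a(-\infty)=a(\xi_2)=0$. On $[\xi_3,\xi_2]$ we have $a'\ge0$ and $Q\le0$. Hence
$$E_1(\xi)\le E_1(\xi_2)=G(\xi_2)\le G(\xi_3)\le |a(\xi_3)|/\rho(\xi_3)^2\le\tfrac12 .$$

Now suppose that $Q(\xi)>0$ and $a'(\xi)\ne0$. We have $(a'^2)'=a'(Q-\re m^{-2})$. Since $b\ge1$,
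$$\re m^{-2}\le\frac{(a^2-1)^+}{(a^2+1)^2},\qquad\text{and}\qquad\int_0^\infty\frac{(a^2-1)^+}{(a^2+1)^2}\,da=\frac12 .$$
If $a'(\xi)>0$, then $a'$ has a first zero in $(\xi,\xi_0]$. Integrating up to that zero gives $a'(\xi)^2\le\frac12$. If $a'(\xi)<0$, we move to the left until either $a'=0$ or $Q=0$. In the first case we again obtain $a'(\xi)^2\le\frac12$. In the second case $G\le\frac12$ at the stopping point, by the first part of the proof. From there to $\xi$ we have $G'\le0$, and \eqref{speed1} follows.
\end{proof}

Let
$$B:=\frac{(a^+)^2b}{2\rho^4}\le B_*:=\frac{a^2}{2b\rho^2}.$$

\begin{lemma}\label{lyap}
On the non-terminal part of $(-\infty,\xi_0]$, the function $D+Ba'$ is nondecreasing and positive. If $b'(\xi_0)=0$, then $D>-B_*\,(a')^+$ at $\xi_0$.
\end{lemma}

\begin{proof}
Where $a\le0$ the derivative of $D+Ba'$ is nonnegative. Where $a>0$, we use \eqref{ode} and the imaginary part of \eqref{energy}, which is $2a'b'=Qb-b/\rho^2+E_2$. We find that $(D+Ba')'=a^2b\rho^{-6}R$, where
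$$R=\rho^2+\frac{a^2-b^2}2\,Q+\frac{a^2-3b^2}{4b}\,E_2+2-\frac{3a^2}{2\rho^2}-2aa'^2 .$$
We claim that $R>0$ at non-terminal points. Since $a>0$ near $-\infty$, this will prove the first assertion.

The function $N(\zeta):=\frac12(|\zeta|+\re\zeta)$ is convex, positively homogeneous, and nondecreasing in $\re\zeta$. We have $a'^2=N(m'^2)$. Thus \eqref{speed1} implies
$$a'^2\le N(\zeta),\qquad\zeta:=\tfrac12+a\min(Q,0)+i(Qb+E_2)+m^{-1}.$$
We will also use the bounds $|m^{-1}+\frac i2|\le\frac12$ and $a/\rho^2\le\frac12$, which follow from $b\ge1$.

\emph{The case $Q\ge0$.} By \eqref{E2}, $0\le Q+E_2\le1$. Hence
$$N(\zeta)\le\tfrac12+N(\tfrac12+\tfrac i2)+\tfrac12Q(b-1)\le\tfrac98+\tfrac12Q(b-1).$$
So $a'^2\le\frac98+\frac12Q(b-1)$ under either alternative of Lemma \ref{speed}, and
$$R\ge\rho^2+\frac{a^2-b^2}2\,Q+\frac{a^2-3b^2}{4b}\,E_2+2-3a-aQ(b-1).$$
The right side is affine in $(Q,E_2)$, which lies in the triangle with vertices $(0,0)$, $(0,1)$, $(1,0)$. At these vertices it is at least, respectively,
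$$a^2-3a+3,\qquad(a-\tfrac32)^2+\frac{a^2}{4b},\qquad\tfrac12(a-b)^2+(a-1)^2+1 .$$
All three are positive.

\emph{The case $Q\le0$.} Replace $a'^2$ by $N(\zeta)$ in $R$. This gives a lower bound which is concave in $(Q,E_2)$ on the quadrilateral with vertices $(0,0)$, $(0,1)$, $(-1,0)$, $(-1,2)$. The first two vertices have just been treated. When $Q=-1$ we have $\re\zeta\le1-a$, so
$$2aN(\zeta)\le2a(1-a)^++a|\im\zeta|\le\tfrac12+a|\im\zeta| .$$
At $(-1,0)$ we have $a|\im\zeta|=ab+ab/\rho^2\le ab+\frac12$. The lower bound is then at least $\frac12(a-b)^2+b^2-\frac12>0$. At $(-1,2)$ we have $|\im\zeta|\le b$. The lower bound is then at least
$$\frac{b+1}{2b}\,a^2-\Big(b+\frac34\Big)a+\frac32(b^2-b+1).$$
This is positive, since its discriminant is $(b+\frac34)^2-3b^2-3/b<0$. The claim is proved.

Now let $b'(\xi_0)=0$. If there are no terminal points, the second assertion follows from $0\le B\le B_*$. Otherwise $a'(\xi_1)\ge0$, so $D+B_*a'>0$ at $\xi_1$. On $(\xi_1,\xi_0]$ we have $b''>0$, and hence $a'b'\le0$. We also have $a''\ge-1/(2\rho^2)$ there, because $Q>0$. Since $\partial_aB_*=ab/\rho^4$ and $\partial_bB_*\le0$,
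\begin{align*}
(D+B_*a')'&=\frac{a^2b}{\rho^4}(1+\rho^{-2})+(\partial_bB_*)\,a'b'+B_*a''\\
&\ge\frac{a^2}{\rho^4}\Big(b-\frac1{4b}\Big)>0 .\qedhere
\end{align*}
\end{proof}

\begin{lemma}\label{rellich}
Suppose that $b=1$ at the point $\phi_0$ of the wall, and let $f:=\int_{-\infty}^{\phi_0}k_2\,d\phi$. Then
$$\int_{-\infty}^{\phi_0}k_1k_2\,d\phi\ge\frac{f^2}{2\pi},\qquad k_1(\phi_0)\le\frac f\pi .$$
\end{lemma}

\begin{proof}
The function $b-1$ is nonnegative and vanishes to second order at $\phi_0$, and $k_2=b_\phi/Z$. Since $K=\HH k_2$,
$$k_1(\phi)=\frac1\pi\,\mathrm{PV}\!\int_\R\frac{k_2(s)}{1-e^{s-\phi}}\,ds=k_1^-(\phi)+k_1^+(\phi),$$
where the two terms come from $s<\phi_0$ and $s>\phi_0$. The kernel is $\frac12$ plus an odd function of $s-\phi$. Therefore
$$\int_{-\infty}^{\phi_0}k_1^-k_2\,d\phi=\frac{f^2}{2\pi}.$$
For $\phi\le\phi_0$, an integration by parts gives
$$k_1^+(\phi)=-\frac{e^\phi}\pi\int_{\phi_0}^\infty(b(s)-1)\Big[\frac{Z_s(s)}{Z(s)^2(e^s-e^\phi)}+\frac{e^s}{Z(s)(e^s-e^\phi)^2}\Big]ds .$$
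So $k_1^+\le0$. Since $e^\phi/Z$ is increasing, $k_1^+/Z$ is nonincreasing. Hence
$$\int_{-\infty}^{\phi_0}k_1^+k_2\,d\phi=-\int_{-\infty}^{\phi_0}(b-1)\,d(k_1^+/Z)\ge0 ,$$
which proves the first inequality. For the second, we write
$$\pi k_1^-(\phi_0)=f+\int_{-\infty}^{\phi_0}b_s\,\frac{e^s}{Z(s)(e^{\phi_0}-e^s)}\,ds .$$
The factor multiplying $b_s$ is increasing. So the last integral is nonpositive, by one more integration by parts.
\end{proof}

\begin{proof}[Proof of Theorem \ref{strict}]
Suppose that $b=1$ at a point $\phi_0$, corresponding to $\xi_0$. Then $b'=0$ there, and
$$f=\im L=\im X=\frac{a^2}{2\rho^2}=B_* .$$
By \eqref{flux} and Lemma \ref{rellich},
$$D(\xi_0)\le-\sqrt\ep\,f^2/\pi\le-B_*\,(a')^+ .$$
This contradicts Lemma \ref{lyap}.

Next suppose that $P_\infty=1$. Then $Q<0$ on the whole wall, so there are no terminal points. Thus $D+Ba'$ is positive and nondecreasing on $\R$. On the positive real axis, $K>0$ and $\ep K_w\le Z/2-1\le Ce^{-\phi}$ for large $\phi$. So $K$ has a finite limit $K_\infty$. The limit is uniform in $S$, because $K_w\to0$.

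It follows that $\im X\to\pi K_\infty$ along the wall. Since $X\in\overline\D$ and $|X|\to\infty$, we must have $K_\infty>0$. Thus $b$ is bounded and $a\sim2K_\infty\phi$. Then $b''=O(\phi^{-3})$ and $b'\to0$, so $b'=O(\phi^{-2})$. Hence $Ba'$, $b'\re L$ and $b'^3$ all tend to $0$. The right side of \eqref{flux} is therefore positive for large $\phi$. But by Cauchy's theorem,
$$2\int_{-\infty}^\phi k_1k_2=\re\int_0^\pi K(\phi+i\psi)^2\,d\psi\to\pi K_\infty^2>0 ,$$
so the left side is negative. This is a contradiction.
\end{proof}

\section{Reformulation as ``identity plus compact''}\label{sec:ipc}

\subsection{Mapping properties}
The map $\T$ gains regularity. It is not compact, however, because it behaves like the convolution $\T_0$ as $\phi\to-\infty$. We remove this part first. Let $Y_\mu$ be the space of continuous functions with finite norm $\|v\|_\mu:=\sup e^{-\mu\phi}|v|$. Fix a smooth function $\chi$ with $0\le\chi\le1$, equal to $1$ for $\phi\le0$ and to $0$ for $\phi\ge1$.

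\begin{lemma}\label{linear}
(i) If $\mu\in(0,1)$ and $\mu\ne\gamma$, then $I-\T_0$ is invertible on $Y_\mu$. Let $\mu_1<\mu_2$ be two such exponents. Suppose that $v\in Y_{\mu_1}$ and $h:=v-\T_0v\in Y_{\mu_2}$. Then $v=Ae^{\gamma\phi}+\tilde v$, with
$$|A|+\|\tilde v\|_{\mu_2}\le C(\|h\|_{\mu_1}+\|h\|_{\mu_2}),$$
and $A=0$ unless $\mu_1<\gamma<\mu_2$. The bounds are locally uniform in $\ep$.

(ii) For $0\le t\le1$, the operator $I-t\chi\T_0$ is invertible on $Y_{\gamma'}$.
\end{lemma}

\begin{proof}
(i) If $0<\re\mu<1$ and $\mu$ is not real, the imaginary parts of $\ep\mu^2$ and $\cot\pi\mu$ have opposite signs. So the only zero of $\ep\mu^2-\cot\pi\mu$ in this strip is the simple zero $\gamma$. The inverse on $Y_\mu$ is $I+\mathcal R_\mu$, where $\mathcal R_\mu$ is convolution with
$$\frac1{2\pi i}\int_{\re\zeta=\mu}\frac{\cot\pi\zeta}{\ep\zeta^2-\cot\pi\zeta}\,e^{\zeta\phi}\,d\zeta .$$
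The integral converges absolutely. Moving the contour slightly shows that $\mathcal R_\mu$ is bounded on $Y_\mu$. Moving it from $\mu_1$ to $\mu_2$ gives the decomposition.

(ii) For $t>0$, replacing $\T_0$ by $t\T_0$ amounts to replacing $\ep$ by $\ep/t$, and $\gamma(\ep/t)<\gamma'$. Write $(I-t\T_0)^{-1}=I+\mathcal R$ on $Y_{\gamma'}$. The commutators of $\chi$ with $\T_0$ and $\mathcal R$ are compact. So are the products of these two operators with $\chi(1-\chi)$. Hence $I+\chi\mathcal R$ inverts $I-t\chi\T_0$ modulo compact operators. By homotopy in $t$, the index is zero.

Suppose that $v=t\chi\T_0v$. Then $v$ vanishes for $\phi\ge1$. Also $v-t\T_0v$ vanishes for $\phi\le0$ and grows polynomially. By (i), $v\in Y_{7/8}$, so $e^{-\phi/2}v\in L^2$. For $\mu=\frac12+ik$ we have
$$\re\frac{\cot\pi\mu}{\mu^2}=-\frac{k\tanh\pi k}{|\mu|^4}<0\qquad(k\ne0).$$
If $v\ne0$, Parseval's identity gives $\int_\R e^{-\phi}v\,\T_0v<0$. But this integral equals $t\int_\R e^{-\phi}\chi(\T_0v)^2\ge0$. Hence $v=0$.
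\end{proof}

\subsection{Final reformulation}
We remove the translation invariance by writing
$$u=u_0+v,\qquad u_0:=\gamma e^{\gamma\phi}\chi .$$
Let $\varpi:=e^{\gamma'\phi}$ for $\phi\le0$ and $\varpi:=(1+\phi)^{-2}$ for $\phi\ge0$. Let $\B$ be the space of continuous $v$ for which $v/\varpi$ is bounded. We identify the spaces for different $\ep$ by means of $v\mapsto v/\varpi$. The operator $\chi\T_0$ maps $Y_{\gamma'}$ into $\B$. So $I-t\chi\T_0$ is invertible on $\B$, and it depends continuously on $(t,\ep)$ in norm. Define
\begin{align*}
\U&:=\Big\{(\ep,v)\in(0,\infty)\times\B:\ \sup|u|<\frac\pi4,\ \int_\R u>0\Big\},\\
\OO&:=\big\{(\ep,v)\in\U:\ X\text{ maps the wall into }\D\big\}.
\end{align*}
On $\U$ we have $\log P_\infty=\frac1\pi\int_\R u$, where $P_\infty$ is the limit of $P$ along the real axis. For $0\le t\le1$, the equation
\begin{equation}\label{homotopy}
u=(1-t)u_0+t\,\T(u)
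\end{equation}
is equivalent to
$$v=\K_t(\ep,v):=t\,(I-t\chi\T_0)^{-1}\big(\T(u)-u_0-\chi\T_0v\big).$$

\begin{theorem}\label{ipc} {\bf (``Identity plus compact'' formulation)}
The map $\K$ is continuous from $[0,1]\times\U$ into $\B$. It is compact on bounded sets on which $\ep$ and $\int_\R u$ stay away from $0$. The set $\OO$ is open. The fixed points of $\K_1$ in $\OO$ are exactly the admissible solutions with $A=\gamma$.
\end{theorem}

\begin{proof}
The following estimates are uniform on the sets in the statement. For $\phi\le0$ we have $J\le Ce^{\gamma\phi}$. So Lemma \ref{est} and \eqref{quad} give
$$X=\frac{\gamma\,e^{\gamma w}}{\cos\pi\gamma}+O(e^{\gamma'\phi}),\qquad\T(u)-\T_0u=O(e^{2\gamma\phi}).$$
Also $\T_0u_0-u_0=O(e^\phi)$. As $\phi\to+\infty$, \eqref{H} gives
$$\ep K=(P_\infty-1)\phi+O(\log\phi),\qquad\ep k_2\to\pi(P_\infty-1).$$
So on the wall $\re X\ge c\phi^2$ and $\im X\ge c\phi$ for large $\phi$, and $\T(u)=O(\phi^{-4})$.

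Thus $\T(u)-u_0-\chi\T_0v$ is $o(\varpi)$ at both ends. It is also locally equicontinuous, and its values depend continuously on $(\ep,v)$. The Arzel\`a--Ascoli theorem gives compactness and continuity.

The same estimates show that $X\in\D$ on the wall outside a locally uniform bounded interval. So $\OO$ is open. A fixed point in $\OO$ is integrable and uniformly H\"older continuous, so $P$ is bounded and the solution is admissible. Conversely, an admissible solution has $b>1$ and $P_\infty>1$ by Theorem \ref{strict}. Then $|X|\ge c\phi^2$ for large $\phi$, so $u=O(\phi^{-4})$. If $A=\gamma$, the solution therefore lies in $\OO$.
\end{proof}

We let $\CC$ be the set of these fixed points, with the topology of $(0,\infty)\times\B$. By Proposition \ref{finger} we may regard its elements as fingers. The functions $\lambda$ and $\sigma$ are continuous on $\CC$.

\section{Global Continuation}\label{sec:gc}

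\subsection{General considerations}
We use the following form of the theorem of Leray and Schauder \cite{LS}; see also \cite{GD}.

\begin{theorem}\label{LS} {\bf (Continuation theorem)}
Let $I$ be a compact interval, $\B$ a Banach space, and $\mathcal V$ a relatively open subset of $I\times\B$. Let $\K:\mathcal V\to\B$ be continuous and locally compact. Suppose that the set of $(\tau,v)\in\mathcal V$ with $v=\K(\tau,v)$ is compact. Then the degree of $v\mapsto v-\K(\tau,v)$ on the slice $\mathcal V_\tau$ is defined and independent of $\tau$. It is unchanged if the slice is replaced by a smaller open set containing all the fixed points. If it is nonzero, there is a compact connected set of solutions which projects onto $I$.
\end{theorem}

\subsection{Compactness}

\begin{proposition}\label{compact}
The part of $\CC$ lying over a compact interval of values of $\ep$ is compact.
\end{proposition}

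\begin{proof}
Take a sequence of solutions $u_n$ with $\ep_n\to\ep\in(0,\infty)$. Translate each so that $X(0)=1$. We usually omit the index $n$, and all constants are independent of it.

\emph{Local bounds.} By Proposition \ref{width}, $Z_\infty\le C$. Hence $1/C\le|P|\le C$ on the wall, and so in $S$. By \eqref{H}, $J\le C$. By \eqref{Z} we have $\int_{-\infty}^0X\le\pi\log Z_\infty\le C$. So Lemma \ref{structure} gives
$$|K_w|\le K\le L\le X\le C/|\phi|\qquad\text{on the negative real axis.}$$
Since $|K_w|\le C$ in $S$, we have $|K|+|X|\le C(1+\phi^+)^2$. By normal families, $K$ and $X$ tend to $0$ as $\phi\to-\infty$, uniformly in $\psi\in[0,\pi]$ and in $n$. The same then holds for $u$ and $U$. It holds for $J$ as well, by \eqref{H} and because $P(\phi)\to1$ uniformly. Passing to a subsequence, we may assume that $u_n$ converges locally uniformly.

\emph{The limit $\phi\to-\infty$.} Let $\mu:=\frac78\gamma(\ep)$ and $h:=u-\T_0u$. The norm $\|u\|_\mu$ is finite, and $J\le C\|u\|_\mu e^{\mu\phi}$. Combine this with \eqref{quad} and the uniform smallness just obtained. For every $\eta>0$ we get
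$$\|h\|_\mu\le\eta\|u\|_\mu+C_\eta .$$
By Lemma \ref{linear}, $\|u\|_\mu\le C$. Now \eqref{quad} gives $\|h\|_{2\mu}\le C$, and Lemma \ref{linear} gives
\begin{equation}\label{tail}
u_n=A_ne^{\gamma(\ep_n)\phi}+O(e^{2\mu\phi}),\qquad0<A_n\le C .
\end{equation}
We may assume that $A_n\to A$. The limit $u$ solves \eqref{eq}, has bounded $P$, and has $X\in\overline\D$ on the wall.

We claim that $A>0$. On the real axis $L_w\le L$, and $1\le L(0)+\frac\ep2L(0)^2$. Hence
\begin{equation}\label{Llower}
L(\phi)\ge ce^\phi\qquad\text{for }\phi\le0 .
\end{equation}
Suppose that $A=0$. Repeated use of \eqref{quad} and Lemma \ref{linear} shows that $u\in Y_\alpha$ for all $\alpha\in(0,1)$. Then $h$ and $\ep L-\iint\HH u$ are $O(e^{7\phi/4})$ at $-\infty$. Writing $\hat g(\alpha):=\int_\R e^{-\alpha\phi}g\,d\phi$, we obtain
$$\hat L(\alpha)=\frac{\hat h(\alpha)}{\ep\alpha^2\sin\pi\alpha-\cos\pi\alpha}+O(1)=O(1)\qquad\text{as }\alpha\uparrow1 .$$
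This contradicts \eqref{Llower}. So $A>0$, and the limit is admissible.

\emph{The limit $\phi\to+\infty$.} By Theorem \ref{strict}, the limit solution has $P_\infty>1$. By \eqref{Z} and \eqref{tail}, the values of $P_\infty$ converge along the sequence. On the real axis $m$ is increasing, and it is unbounded for the limit solution. So the first inequality in \eqref{Pbound} gives $P\ge1+c$ on a half-line $[\phi_1,\infty)$, for all large $n$. Hence $X\ge c\phi^2$ for large real $\phi$. By \eqref{Xw} and \eqref{Theta}, $|u_n|\le C\phi^{-4}$ there.

Since $A_n\to A>0$, the translations which restore the normalization $A_n=\gamma(\ep_n)$ converge. The bounds at the two ends now give convergence in $\B$. The limit belongs to $\CC$ by Theorem \ref{ipc}.
\end{proof}

\subsection{Computation of the degree}

\begin{proposition}\label{degree}
For all sufficiently large $\ep$, the degree of $v\mapsto v-\K_1(\ep,v)$ on $\OO_\ep$ is $1$. Moreover, every solution in $\OO_\ep$ has $u\ge0$.
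\end{proposition}

\begin{proof}
As $\ep\to\infty$ we have $\gamma\to0$ and $1/\ep=\pi\gamma^3(1+o(1))$. Let $u$ solve \eqref{homotopy} in $\U_\ep$ for some $t\in[0,1]$. Then $|u|\le\pi/5$, and $u$ is locally H\"older continuous. In the first two steps the constants are independent of $\ep$, $t$ and $u$.

\emph{Step 1.} Let $c_0\in(0,\frac12)$ be a small constant, and define $\phi_*<0$ by $e^{\gamma\phi_*}=c_0$. For $\phi_1\le\phi_*$, put $\eta:=\gamma e^{\gamma\phi_1}$ and
$$W:=\eta\max\{e^{\gamma'(\phi-\phi_1)},e^{(\phi-\phi_1)/2}\},\qquad\tilde v:=u-\gamma e^{\gamma\phi}.$$
We claim that
\begin{equation}\label{step1}
|\tilde v|\le W/10\quad\text{on }\R .
\end{equation}
The quantity $\sup|\tilde v|/W$ is continuous in $\phi_1$ and tends to $0$ as $\phi_1\to-\infty$. So it suffices to show that \eqref{step1} implies $|\tilde v|\le W/20$.

Let $f_1:=e^{\gamma\phi}$ and $f_2:=\eta e^{(\phi-\phi_1)/2}\le W$. Where $f_2\ge40$, both $|u|$ and $\gamma f_1$ are at most $W/40$, provided that $\gamma$ is small. Where $f_2\le40$ we have $\phi\le0$, because $|\phi_1|\ge\gamma^{-1}\log2$. In that region
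$$\tilde v=t\big(\T_0\tilde v+\T(u)-\T_0u\big).$$
The bounds for $\ell$ give
$$\ep^{-1}|\ell|*W\le\big((\gamma/\gamma')^3+o(1)\big)W=\big(\tfrac8{27}+o(1)\big)W .$$
By \eqref{step1}, $|u|\le2\gamma f_1+f_2$ on $\R$, so $J\le C(f_1+f_2)$. In the region $f_2\le40$, Lemma \ref{est} and \eqref{quad} then give
$$|\T(u)-\T_0u|\le C(\gamma f_1^2+\gamma^3f_2^2)\le C(c_0+\gamma^3)W .$$
Since $\frac8{270}<\frac1{20}$, the claim follows when $c_0$ is fixed small enough and $\ep$ is large.

Apply \eqref{step1} with $\phi_1=\phi$. For $\phi\le\phi_*$ we obtain
$$u\ge\tfrac9{10}\gamma e^{\gamma\phi},\qquad U\le C\gamma e^{\gamma\phi},\qquad J\le Ce^{\gamma\phi}.$$
By \eqref{H}, $P(\phi)-1\ge\frac14e^{\gamma\phi}$, and so $\ep K(\phi)\ge e^{\gamma\phi}/4\gamma$. On the wall $\ep(k_2)_\phi=|P|\sin u$. Using Lemma \ref{est} to pass to the wall, we conclude that
\begin{equation}\label{reserve}
k_2>0,\qquad\ep(k_1-k_2)\ge\frac{e^{\gamma\phi}}{5\gamma}\qquad\text{for }\phi\le\phi_* .
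\end{equation}

\emph{Step 2.} We claim that $k_1>k_2>0$ on the whole wall. If not, let $\phi^*>\phi_*$ be the first point where this fails. Up to $\phi^*$ we have $\re X>0$, so $u\ge0$ and $k_2$ is nondecreasing. Thus $k_1=k_2$ at $\phi^*$. On the wall,
$$\ep(k_1-k_2)_\phi=|P|(\cos u-\sin u)-1\ge-1 .$$
Let $V(\phi):=\int_\R e^{-|s-\phi|}|u(s)|\,ds\le2$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{average}
\begin{split}
\int_\phi^{\phi+1}\log|P(s+i\pi)|\,ds&=\frac1\pi\int_\R u(s)\log\Big|\frac{e^{\phi+1}-e^s}{e^\phi-e^s}\Big|\,ds\\
&=\frac1\pi\int_{-\infty}^\phi u+O\big(V(\phi)^{1/2}\big).
\end{split}
\end{equation}
Consider the intervals $[\phi_j,\phi_j+1]\subset[\phi_*,\phi^*]$, where $\phi_j=\phi_*+j$. We have $\log(\cos u-\sin u)\ge-C|u|$. So by Jensen's inequality, $k_1-k_2$ can have a net decrease over such an interval only if
$$\int_{-\infty}^{\phi_j}u\le CV(\phi_j)^{1/2}.$$
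The left side is at least $\frac9{10}c_0$. Each such $j$ therefore has $V(\phi_j)\ge c$ and $\int_{-\infty}^{\phi_j}u\le C$. If $n$ is the last such index, then
$$\sum_{0\le j\le n}V(\phi_j)\le C\Big(1+\int_{-\infty}^{\phi_n}u\Big)\le C .$$
So the number of these indices is bounded. Consequently $\ep(k_1-k_2)$ drops by at most $C$ between $\phi_*$ and $\phi^*$. For small $\gamma$ this contradicts \eqref{reserve}.

\emph{Step 3.} Fix a large $\ep$. By Step 2, $u\ge0$, and so $\int_\R u\ge\frac9{10}c_0$. For $\phi\ge\phi_*$ we have on the wall
$$\im X\ge\im L\ge k_2(\phi_*)(\phi-\phi_*).$$
Here $k_2(\phi_*)$ is bounded below uniformly in $t$ and $u$, by the lower bound for $u$ and by \eqref{average}. By \eqref{Theta} and \eqref{step1}, the solutions of \eqref{homotopy} are bounded in $\B$. By Theorem \ref{ipc} they form a compact subset of $[0,1]\times\U_\ep$. Since $\K_0=0$, the degree on $\U_\ep$ is $1$.

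Finally let $t=1$. Near $-\infty$, $X$ maps the wall into $\D$. As long as it does, $Z$ is positive on the wall and $b_\phi=Zk_2>0$. So $b$ cannot return to $1$. Thus every fixed point in $\U_\ep$ lies in $\OO_\ep$, and the degree on $\OO_\ep$ is also $1$.
\end{proof}

\subsection{Application of the abstract theorem}

\begin{proof}[Proof of Theorem \ref{main}]
By Proposition \ref{finger}, the elements of $\CC$ are symmetric fingers with analytic interfaces of positive curvature. By Theorem \ref{ipc} and Proposition \ref{compact}, Theorem \ref{LS} applies to $\K_1$ on $\OO$ over any compact interval of values of $\ep$. By Proposition \ref{degree} the degree is $1$. This proves (a). Since $\lambda=1-1/(2P_\infty)$, part (b) follows from Theorem \ref{strict} and Proposition \ref{width}.

For (c), take a sequence with $\ep\to0$, normalized by $X(0)=1$. The functions $X$ and $L$ are images under $\HH$ of nonnegative functions, and they are at most $1$ at $w=0$. So they form normal families in $|\psi|<\pi$, and $P=1+\ep L_{ww}\to1$ there. By (b), $Z_\infty\to2$. Pass to a subsequence along which $X$ converges. The limit is not constant, because $X(0)=1$ and $\int_{-\infty}^0X\le C$.

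By \eqref{Z}, the functions $Z$ converge for $0<\psi\le\pi$, and the limit satisfies $1<Z<2$ on the wall. In the limit $m^{-2}=1-2/Z$. Hence $\arg X=\pi/2$ on the wall, while $\arg X=0$ on the real axis. Since $\arg X$ is bounded, $X=e^{w/2}$. The curvature $\kappa=X_w/(\delta P)$ therefore converges to $2X_w=\sin\theta$, locally uniformly for $0<\theta\le\pi/2$. The curve with $\kappa=\sin\theta$ and tip at the origin is $x=\log\cos y$. This proves (c).

For (d), Proposition \ref{obstruction} gives $\ep\delta^2\le\sigma_*$. So $\delta\to0$ and $\lambda\to1$. For large $\ep$ we have $u\ge0$, so $P$ increases from $1$ along the real axis. On the wall $Z\le C|P|$. Therefore \eqref{Z}, \eqref{average} and \eqref{H} give, for real $\phi\le0$,
\begin{equation}\label{thetaP}
\int_{-\infty}^\phi\theta\le C\big(1+\log P(\phi)\big).
\end{equation}
On the other hand $X_\phi=KP\le P\sqrt{2X/\ep}$. So the left side of \eqref{thetaP} is at least $c\sqrt\ep\,X(\phi)^{3/2}/P(\phi)$.

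Regard $P$ and $L$ as functions of $X\in(0,1]$. We have just shown that $P\to\infty$ for each fixed $X$. Hence $L=\int_0^XdX/P\to0$ uniformly. Also the value $X_2$ at which $P=2$ tends to $0$.

Along the part of the interface where $X\le X_2$, the height changes by $\delta\int P\tan\theta\,d\phi$. This is $O(\delta)$ by \eqref{thetaP}. On the remaining part we use the identity $\frac\sigma2\kappa^2=X-L$. It gives
$$\lambda\pi=O(\delta)+\sqrt{\frac\sigma2}\int_{X_2}^1\frac{X\,dX}{\sqrt{(1-X^2)(X-L)}} .$$
Since $X-L\ge\frac12(X-X_2)$, the integrands are uniformly integrable. So the integral tends to $\int_0^{\pi/2}\sqrt{\sin\theta}\,d\theta$, and $\sigma\to\sigma_*$. This proves (d).

Finally, consider the continuum given by (a) for $I=[1/n,n]$. At $\ep=1/n$ it has $\sigma\le1/n$ and $\lambda\le\frac12+n^{-2/3}$. At $\ep=n$ it has $\sigma=\sigma_*-o(1)$ and $\lambda=1-o(1)$. By connectedness, every $\lambda\in(\frac12,1)$ and every $\sigma\in(0,\sigma_*)$ is attained in $\CC$. By Proposition \ref{obstruction}, no convex symmetric finger has $\sigma\ge\sigma_*$.
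\end{proof}

\end{document}
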